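\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\MU}{\mathcal{U}}
\newcommand{\MD}{\mathcal{M}_{\mathrm{Dol}}}
\newcommand{\MH}{\mathcal{M}_{\mathrm{Hit}}}
\newcommand{\BMD}{\overline{\mathcal{M}}_{\mathrm{Dol}}}
\newcommand{\BMH}{\overline{\mathcal{M}}_{\mathrm{Hit}}}
\newcommand{\HMD}{\widehat{\mathcal{M}}_{\mathrm{Dol}}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\da}{\dagger}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}

\begin{document}

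\title[The Riemann--Zariski compactification]{The Kobayashi--Hitchin Map on the\\ Riemann--Zariski Compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
He, Mazzeo, Na and Wentworth showed that the $\mathrm{SL}(2,\C)$ Kobayashi--Hitchin map does not extend continuously from the algebraic compactification of the Dolbeault moduli space to the compactification by limiting configurations. They suggested that a third compactification should dominate both. We prove that the inverse limit of all projective compactifications does so, in every rank and with no condition on the spectral curve, and that no single projective compactification does. The underlying result is that the limit of a family of harmonic bundles on curves depends only on the valuation which the family defines. It follows that solutions of Hitchin's equations converge in every algebraic one-parameter degeneration, including those in which the curve degenerates. Along a $\C^*$ orbit, the limit is a variation of Hodge structure on the reduced spectral curve.
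\end{abstract}
\maketitle

\section{Introduction}
Fix a closed Riemann surface $\Sigma$ of genus $g\geq2$ and an integer $r\geq 2$. Let $\MD$ be the moduli space of polystable $\mathrm{SL}(r,\C)$ Higgs bundles on $\Sigma$, and $\MH$ the moduli space of solutions of the $\mathrm{SU}(r)$ Hitchin equations. The theorem of Hitchin \cite{Hi} and Simpson \cite{Si88,Si94} provides a homeomorphism
$$\Xi:\MD\longrightarrow\MH\ .$$
The two sides are compactified by different means. The $\C^*$ action produces a projective variety $\BMD$ \cite{Ha,dC}. For $r=2$, adjoining limits of solutions produces a space $\BMH$ \cite{MSWW,Mo,Ta}. He, Mazzeo, Na and Wentworth \cite{HMNW} studied the map $\overline\Xi:\BMD\to\BMH$ given by limits along rays. They proved that it is discontinuous over part of the discriminant locus, and raised the question of a refined compactification dominating both spaces.

In this paper we answer that question in every rank. For $r\geq3$ the spectral curve can be nonreduced, the eigenvalues of the Higgs field can separate at several rates, and a limit need not be flat. A \emph{limiting configuration} will therefore be a harmonic bundle on a finite cover of a punctured surface (Definition \ref{def_lc}). These form the boundary of a compact metrizable space $\BMH$, which for $r=2$ is the space above. On the algebraic side, consider the \emph{Riemann--Zariski compactification}
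$$\HMD=\varprojlim X\ ,$$
where $X$ runs over the projective varieties containing $\MD$ as a dense open subset, with their classical topology. It is a compact Hausdorff space in which $\MD$ is open and dense, and it maps onto $\BMD$.

\begin{theorem}\label{thm_main}
Let $r\geq2$.
\begin{enumerate}
\item The map $\Xi$ extends to a continuous surjection $\widehat\Xi:\HMD\to\BMH$.
\item There is no projective compactification $X$ of $\MD$ such that $\Xi$ extends to a continuous map $X\to\BMH$.
\end{enumerate}
\end{theorem}

Thus blowing up the boundary of $\BMD$ makes the discontinuity uniformly as small as one likes, but never removes it. The ends of the $\C^*$ orbits give a set-theoretic section of $\HMD\to\BMD$ over the boundary, and $\overline\Xi$ is the composition of $\widehat\Xi$ with this section. In particular, $\overline\Xi$ is defined in every rank. Its values are described by the next result, a counterpart at $t=\infty$ of Simpson's theorem on the limit at $t=0$ \cite{Si92}.

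\begin{theorem}\label{thm_ray}
Let $(E,\vp)$ be any polystable Higgs bundle of degree zero on $\Sigma$, and let $Z$ be the finite set where distinct eigenvalues of $\vp$ meet. As $t\to\infty$ in $\C$, the solutions associated to $(E,t\vp)$ converge on $\Sigma\setminus Z$ to a limiting configuration. This limit is a polarized complex variation of Hodge structure on the part of the reduced spectral curve lying over $\Sigma\setminus Z$.
\end{theorem}

The method also allows the curve to vary.

\begin{theorem}\label{thm_arc}
Let $\mathcal C\to T$ be a flat projective family of curves over a smooth algebraic curve $T$, with smooth connected fibers away from a point $0\in T$. Let $(E_s,\vp_s)$, $s\neq0$, be an algebraic family of polystable Higgs bundles of degree zero on these fibers. For each generically reduced component $Y$ of $\mathcal C_0$ there is a finite set $Z\subset Y$ such that, as $s\to0$, the associated solutions converge on $Y\setminus Z$ to a limiting configuration.
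\end{theorem}

Convergence along rays was proved in rank two by Mazzeo, Swoboda, Weiss and Witt \cite{MSWW} for smooth spectral curves, and by Mochizuki \cite{Mo} for singular ones. In higher rank, Collier and Li \cite{CL} treated cyclic Higgs bundles, and Fredrickson \cite{Fr} a class of smooth spectral curves. Mochizuki and Szab\'o \cite{MoS} treated reduced spectral curves when the curve is locally irreducible or the spectral sheaf comes from the normalization, and obtained uniform estimates in certain families. They asked whether the limit is independent of the subsequence. See also \cite{He} for sequential compactness, \cite{HHL} for rates of convergence, and \cite{Sw} for gluing near a nodal curve.

The usual approach is to write down a candidate for the limit and then build approximate solutions from it. We proceed without a candidate. Consequently we obtain neither a formula for the limit nor a rate of convergence. A divergent family of Higgs bundles is a single Higgs bundle over a valued field. Its harmonic metric is described, up to a small error, by finitely many rational frames and finitely many limiting metrics. An embedding of valued fields carries this description to any other family with the same valuation, where it can be compared with the true harmonic metric. The comparison is possible because the Higgs field may be ignored on the long annuli between different scales.

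Several ingredients have earlier sources. The local estimate is a variant of Simpson's main estimate \cite{Si90}, as developed in \cite{Mo}. Dirichlet problems were used for large solutions in \cite{MoS}. The use of H\"ormander's estimate to make an analytic limit algebraic is familiar from \cite{DS}. The use of valuations to compactify character varieties is due to Morgan and Shalen \cite{MS}; see \cite{BIPP} for the real spectrum. Ultrapowers of $\C$ are applied to other degeneration problems in \cite{DHL,FG}.

The plan is as follows. Section \ref{sec_background} collects background on harmonic metrics and valued fields. Section \ref{sec_compactness} constructs the analytic compactification. In Section \ref{sec_frames} we describe a degenerating harmonic metric by rational frames, and in Section \ref{sec_transfer} we show that its limit depends only on the valuation. The main theorems are deduced in Section \ref{sec_map}. The Appendix contains the computation behind Theorem \ref{thm_main}(2).

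\section{Background on harmonic metrics and valuations}\label{sec_background}
This section fixes notation and states the standard results that will be used.

\subsection{Harmonic metrics}
A metric $h$ on a Higgs bundle $(E,\vp)$ is \emph{harmonic} if $F_h+[\vp,\vp^\da]=0$. We call the pair $(A,\vp)$, where $A$ is the Chern connection, a \emph{solution}. In a local coordinate $w$ we write $\vp=\Phi\,dw$, and $|F|$ is the norm of the coefficient of $dw\wedge d\bar w$. The measure $|F|\,d\mathrm{Area}$ is independent of the coordinate.

Let $s$ be a holomorphic section with $\vp s=0$. The Bochner formula gives (cf.\ \cite[Lemma 3.1]{Si88})
\begin{align}
\pa_w\pa_{\bar w}\log|s|^2&\geq-\bigl|F_h+[\vp,\vp^\da]\bigr|&&\text{for any $h$,}\label{eq_log}\\
\pa_w\pa_{\bar w}|s|^2&=|\nabla_ws|^2+|\Phi^\da s|^2&&\text{for harmonic $h$.}\label{eq_bochner}
\end{align}
We apply these to morphisms of Higgs bundles, and we also use \eqref{eq_log} with $\vp=0$.

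If $\Phi$ is upper triangular in a unitary frame, then $\sum_{a\leq k}[\Phi,\Phi^\da]_{aa}=\sum_{a\leq k<b}|\Phi_{ab}|^2$. This gives Henrici's inequality
\begin{equation}\label{eq_henrici}
\sum_{a<b}|\Phi_{ab}|^2\leq C_r\,\bigl|[\Phi,\Phi^\da]\bigr|\ .
\end{equation}

We need two existence theorems. By Donaldson \cite{Do}, a holomorphic bundle on a closed disc or annulus has a flat Hermitian metric with any prescribed smooth boundary values. The second is H\"ormander's theorem \cite[Ch.\ VIII, \S6]{De}. If a Hermitian holomorphic bundle on a domain in $\C$ has curvature $iF\geq\nu\,i\,dz\wedge d\bar z$ for a function $\nu\geq0$, then $\pa_{\bar z}u=f$ has a solution with
\begin{equation}\label{eq_hormander}
\int|u|^2\leq\int\nu^{-1}|f|^2\ ,
\end{equation}
provided the right side is finite.

\subsection{Ultrapowers and types}
Our families will be indexed by a set carrying an ultrafilter $\MU$. Limits are taken along $\MU$, and an assertion about a family is understood to hold for a set of indices in $\MU$. Constants are independent of the index, which we often suppress.

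Families of complex numbers, modulo equality on a set in $\MU$, form an algebraically closed field $\K$. For a complex variety $T$, a point of $T(\K)$ is a family of points of $T(\C)$. The bounded families form a valuation ring $\MO\subset\K$ with residue field $\C$. We write $\st a\in\PP^1(\C)$ for the limit of $a\in\K$. We write $a\lesssim b$ if $a\in b\MO$, $a\asymp b$ if also $b\lesssim a$, and $a\ll b$ if $\st(a/b)=0$.

Taking the product of $\MU$ with a free ultrafilter on $\mathbb N$ changes no limits, so we assume that $\K\neq\C$. Then $\K$ is countably saturated: countably many conditions, each imposed index by index, have a common solution whenever every finite subcollection does \cite[\S6.1]{CK}.

Let $\K'$ be a second such field. Tuples $x$ in $\K$ and $x'$ in $\K'$ have the \emph{same type} if
$$f(x)\lesssim g(x)\iff f(x')\lesssim g(x')$$
for all complex polynomials $f,g$. This says that they satisfy the same equations and define the same valuation. For points of projective space we use homogeneous polynomials of equal degree. A statement is \emph{elementary} if it is a first order statement built from the field operations, the relation $\lesssim$, and complex constants. Quantifier elimination for algebraically closed, nontrivially valued fields gives the following.

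\begin{theorem}[{\cite{Ro}, \cite[\S3]{vdD}}]\label{thm_QE}
Tuples of the same type satisfy the same elementary statements.
\end{theorem}

\begin{lemma}\label{lem_sigma}
Suppose that $x$ and $x'$ have the same type. Every countable subset of $\K$ lies in a subfield $L\supset\C(x)$ admitting a $\C$-linear field embedding $\sigma:L\to\K'$ such that $\sigma x=x'$ and $\sigma$ preserves all elementary statements.
\end{lemma}
\begin{proof}
Choose a countable subfield $L_0\subset \K$ which contains $x$ and the given set, and contains $\st a$ for each bounded $a\in L_0$. Put $k=L_0\cap\C$. We first seek a $k$-homomorphism $\sigma:L_0\to\K'$ with $\sigma x=x'$ and $\st\sigma a=\st a$ for all $a$. Any finitely many of these requirements can be met, by Theorem \ref{thm_QE}. A prescribed limit amounts to countably many inequalities imposed index by index, so all the requirements can be met at once.

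Suppose that $c_j\in\C$ are linearly independent over $k$, that $a_j\in L_0$, and that $a_j\lesssim a_1\neq0$ for all $j$. Dividing by $a_1$ and taking limits gives $\sum c_ja_j\asymp a_1$. In the same way $\sum c_j\sigma a_j\asymp\sigma a_1$. Hence $\sigma$ extends to the compositum $L$ of $L_0$ and $\C$ and preserves $\lesssim$. Now apply Theorem \ref{thm_QE} again.
\end{proof}

\section{Limiting configurations and the analytic compactification}\label{sec_compactness}
In this section we prove a local curvature estimate which allows arbitrarily large Higgs fields, and use it to define $\BMH$.

\subsection{Limiting configurations}
\begin{definition}\label{def_lc}
A \emph{limiting configuration} on a Riemann surface is a solution $(A,\psi)$ together with an unordered decomposition of the bundle. The decomposition is given locally by parallel orthogonal projections $\Pi_I$ with $\sum\Pi_I=1$, $[\Pi_I,\psi]=0$ and $\Tr(\psi\Pi_I)=0$.
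\end{definition}

The indices $I$ are the sheets of a finite unramified cover, and the images of the $\Pi_I$ form a harmonic bundle on that cover. We call these images the \emph{blocks}.

Suppose that, locally, the eigenvalues of a family of solutions $(A_i,\vp_i)$ fall into \emph{clusters} $I$. By this we mean that differences within a cluster are bounded and differences between clusters tend to infinity. Let $\Pi_{I,i}$ be the holomorphic spectral projection of the cluster and $\lambda_{I,i}$ its mean eigenvalue. The \emph{residual field} is
$$\psi_i=\vp_i-\sum_I\lambda_{I,i}\Pi_{I,i}\ .$$
We say that the family \emph{converges} to a limiting configuration if, after unitary identifications over each compact set, $(A_i,\Pi_{I,i},\psi_i)$ converges smoothly to $(A,\Pi_I,\psi)$. If in addition $\ep_i\to0$ and the forms $\ep_i\lambda_{I,i}$ are locally bounded, then $\ep_i\vp_i$ converges to a field $\hat\vp$ which is scalar on each block. We call $\hat\vp$ the \emph{leading term}.

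When the blocks have rank one, $\psi=0$ and $(A,\hat\vp)$ solves the decoupled equations $F_A=0$, $[\hat\vp,\hat\vp^\da]=0$, $\bar\pa_A\hat\vp=0$.

\subsection{The local estimate}
\begin{proposition}\label{prop_local}
Consider solutions of rank $r$ on the unit disc such that the eigenvalues of $\Phi$ are holomorphic functions, and every difference $\delta$ of two eigenvalues satisfies
\begin{equation}\label{eq_H}
|\delta'|\leq B(1+|\delta|)^{3/2}\ .
\end{equation}
Every family of such solutions converges to a limiting configuration. In particular, on a given compact set each $|\nabla^kF|$ is bounded in terms of $r$ and $B$.
\end{proposition}
\begin{proof}
By Marty's criterion and the maximum principle, each difference converges locally uniformly either to a holomorphic function or to $\infty$. This defines the clusters.

\emph{Step 1.} Assume for now that $|F|$ is bounded on compact sets. Let $J$ be a proper nonempty union of clusters, $\Pi_J$ its projection, and $G_J(w)$ the distance from the eigenvalues in $J$ to the others. Then $G_J\to\infty$. At a point, choose a unitary frame in which $\Phi$ is triangular and
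$$\Phi=\begin{pmatrix}\Phi_1&Y\\0&\Phi_2\end{pmatrix},\qquad \Pi_J=\begin{pmatrix}1&X\\0&0\end{pmatrix},\qquad Y=\Phi_1X-X\Phi_2\ .$$
By \eqref{eq_henrici}, the off-diagonal entries of $\Phi$ are bounded. Hence $\frac12G_J|X|\leq|Y|\leq C$. It follows that the $\Pi_I$ and $\psi$ are locally bounded.

The lower left block of $[\Phi^\da,\Pi_J]$ is $Y^\da$, and $|\Pi_J|^2-|X|^2$ is constant. So \eqref{eq_bochner} gives $4\pa_w\pa_{\bar w}|X|^2\geq G_J^2|X|^2$. By \eqref{eq_H}, the functions $(1+|\delta|)^{-1/2}$ are uniformly Lipschitz. Thus $G_J$ varies by at most a factor of $2$ on the disc of radius $cG_J(w)^{-1/2}$ about $w$. The maximum principle on this disc yields
\begin{equation}\label{eq_decay}
|\Pi_J-\Pi_J^\da|\leq C\exp(-c\,G_J^{1/2})\ .
\end{equation}

\emph{Step 2.} We keep the assumption of Step 1. At a given point, join the cluster means by a spanning tree of least total length. Removing an edge $e$ cuts off a union of clusters $J_e$, and $e$ is a shortest segment joining a mean in $J_e$ to one outside it. Omitting $dw$, we have
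$$\Phi=\psi+(\text{a scalar})+\sum_e\delta_e\Pi_{J_e}\ ,$$
where $\delta_e$ is a difference of means and $|\delta_e|\leq G_{J_e}+C$ at the given point. If $P$ commutes with $\Pi_J$, then $[\Pi_J,P^\da]=[\Pi_J-\Pi_J^\da,P^\da]$. Expand $[\Phi,\Phi^\da]-[\psi,\psi^\da]$ and apply this identity, or its adjoint, to the longest edge occurring in each term. Each term becomes a product of some $\Pi_J-\Pi_J^\da$, one or two scalars of size $O(G_J)$, and a bounded holomorphic endomorphism or its adjoint. By \eqref{eq_decay}, $F+[\psi,\psi^\da]\to0$ locally uniformly.

Suppose that $F$ is locally bounded in $C^k$. In a local Coulomb gauge, the bounded holomorphic sections $\Pi_J$ and $\psi$ are then bounded in $C^{k+1,1/2}$. Interpolate with \eqref{eq_decay} on the discs of Step 1. The derivatives of $\Pi_J-\Pi_J^\da$ up to order $k+1$ decay faster than any power of $G_J$. By Cauchy's estimates, those of the scalar factors grow at most polynomially in $G_J$. Hence $F$ is locally bounded in $C^{k+1}$. By induction the family converges smoothly. The limiting projections are holomorphic and self-adjoint, hence parallel, so the limit is a limiting configuration.

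\emph{Step 3.} It remains to bound $|F|$. If it is unbounded on a compact set, choose $R<1$ and maximum points $w_i$ of $(R-|w|)^2|F|$ on $|w|\leq R$ such that the maxima tend to infinity. Rescale about $w_i$ by $\varrho_i=|F(w_i)|^{-1/2}$. We obtain solutions on discs exhausting $\C$, with $|F|\leq4$ and $|F(0)|=1$. They satisfy \eqref{eq_H} with $B\varrho_i^{1/2}$ in place of $B$. By Steps 1 and 2 they converge to a solution $(A,\psi)$ on $\C$ with $|F_A(0)|=1$, and the eigenvalues of $\psi$ are constant. By \eqref{eq_henrici} and \eqref{eq_bochner}, $|\psi|^2$ is bounded and subharmonic, hence constant. Then \eqref{eq_bochner} gives $[\psi,\psi^\da]=0$, a contradiction.

The uniform bounds follow by applying the first assertion to a sequence violating them.
\end{proof}

Condition \eqref{eq_H} will be checked with the following observation.

\begin{lemma}\label{lem_bloch}
Let $\delta$ be a nowhere vanishing holomorphic function on the unit disc which is constant or takes each value at most $N$ times. Then $|\delta'(0)|\leq C_N|\delta(0)|$.
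\end{lemma}
\begin{proof}
The image of $\log\delta$ contains no disc of radius greater than $\pi N$. Apply Bloch's theorem.
\end{proof}

\subsection{The analytic compactification}
The \emph{collision set} of a Higgs bundle is the zero set of the lowest nonzero coefficient of $\prod_{a\neq b}(T-\lambda_a+\lambda_b)$. On $\Sigma$ it has at most $r(r-1)(2g-2)$ points. Away from it, the eigenvalues are locally holomorphic, and each difference is either identically zero or nowhere zero. The differences are algebraic functions of bounded degree, so Lemma \ref{lem_bloch} applies to them. By Proposition \ref{prop_local}, every family in $\MH$ converges off the limit of its collision sets.

For a solution on $\Sigma$, put $t=\max_k\|\Tr\vp^k\|^{1/k}$ and $\ep=(1+t)^{-1}$. The function $t$ is proper, by the properness of the Hitchin map. We encode the solution by the quadruple $(A,\Gamma,\ep\vp,\ep)$, where $\Gamma\subset\End E\oplus(\End E\otimes K_\Sigma)$ is the graph of $\mathrm{ad}\,\vp$. If $t\to\infty$, the quadruples converge off a finite set to $(A,\Gamma,\hat\vp,0)$, where
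$$\Gamma=\{(X,[\psi,X]+Y)\mid X\text{ block diagonal},\ Y\text{ with zero diagonal blocks}\}\ .$$
This subbundle determines the blocks and $\psi$. We identify two quadruples if, off a finite set, they differ by a unitary gauge transformation and by a common constant phase in the last two entries.

Fix a metric on $\Sigma$ and a measurable unit section of $K_\Sigma$. For almost every $(p_1,\dots,p_k)\in\Sigma^k$, record the parallel transports along the shortest geodesics between the $p_j$, and the values of the last three entries at the $p_j$. Modulo $\mathrm U(r)^k\times\mathrm U(1)$, this is a measurable map from $\Sigma^k$ to a fixed metric space. We give the set of classes of quadruples the topology of convergence in measure of all these maps, and let $\BMH$ be the closure of $\MH$.

\begin{proposition}
The space $\BMH$ is compact and metrizable, and contains $\MH$ as an open dense subset. Each boundary point is a limiting configuration with a nonzero leading term, the latter taken modulo phase.
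\end{proposition}
\begin{proof}
For metrizability we must show that the maps separate classes. Suppose that they agree for two quadruples. For almost every sequence $p_1,p_2,\dots$, compactness of the groups gives one phase and unitary maps of the fibers over the $p_j$ matching all the data. Almost every sequence is dense. By continuity these maps extend, off a finite set, to an isomorphism which matches the fields and commutes with transport along short geodesics. It is therefore parallel.

Smooth convergence off a finite set implies convergence in measure of the maps. So a family in $\MH$ converges in $\MH$ if $t$ is bounded, and to a point with $\ep=0$ otherwise. The remaining assertions follow.
\end{proof}

For $r=2$, convergence to the boundary is the notion used in \cite[\S4.2]{HMNW}.

\section{Necks and rational frames}\label{sec_frames}
In this section we describe a degenerating harmonic metric, up to a small error, by finitely many algebraic data.

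\subsection{Direct image to the projective line}\label{subsec_setup}
Let $T$ be a complex variety carrying a family of smooth connected curves in $\PP^N$, with an algebraic family of polystable Higgs bundles of degree zero. Let $z$ be a ratio of linear forms which is nonconstant on each curve. A point $\tau\in T(\K)$ gives a Higgs bundle $(E,\vp)$ on a curve $C$ over $\K$. We choose a harmonic metric $h$ on each member of the family.

Put $V=z_*E$, $n=\operatorname{rank}V$ and $m=n!$. Let $\Delta\subset\PP^1(\K)$ be the finite set consisting of the branch values of $z$ and the image of the collision set. After a constant M\"obius transformation we may assume that $\Delta\subset\MO$. Off $\Delta$, the bundle $V$ is locally the orthogonal sum of the harmonic bundles on the sheets of $z$. We form eigenvalue differences and clusters on each sheet separately. A \emph{rational section} of $V$ is one defined over $\K$. Equivalently, it is a family of meromorphic sections with a bounded number of poles, counted with multiplicity.

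\subsection{The neck decomposition}
A \emph{neck} is a triple $c,\rho_-,\rho_+\in\MO$ with $\rho_-\ll\rho_+$. For $S>0$ it defines the region
$$N(S)=\{e^S|\rho_-|<|z-c|<e^{-S}|\rho_+|\}\ ,$$
which is a punctured disc if $\rho_-=0$. The \emph{depth} $D$ of a point is the supremum of the $S$ for which it lies in $N(S)$. On a neck we use the coordinate $u=\log(z-c)$, and we write eigenvalue differences as $\delta\,du$.

\begin{lemma}\label{lem_necks}
There is a finite collection of necks with the following properties.
\begin{itemize}
\item[(a)] For all large $S$, the regions $N(S)$ are disjoint and avoid $\Delta$. Each point of $\Delta$ is the center of a neck with $\rho_-=0$. The components of the complement of $\Delta\cup\bigcup N(S)$, called \emph{thick pieces}, converge to compact domains which are bounded by circles and avoid the limit of $\Delta$. Here the outer piece is viewed in $\PP^1$, and every other piece in the coordinate $w=(z-c)/\rho_-$ of the neck enclosing it.
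\item[(b)] On each neck, the number of differences with $\delta(p)\asymp1$ is the same at all $\K$-points $p$ of unbounded depth.
\end{itemize}
For any collection satisfying \textup{(a)} and \textup{(b)}, the solutions converge on each thick piece, and on each neck
\begin{equation}\label{eq_neck}
|\nabla^kF|\leq C_kD^{-2}
\end{equation}
for all large $D$. In particular, $\int|F|$ is bounded.
\end{lemma}
\begin{proof}
For each $c\in\Delta$, order the numbers $1$ and $c-c'$, $c'\in\Delta$, by $\lesssim$. Each pair of consecutive classes defines a neck. Two centers with $c-c'\lesssim\rho_-$ define the same neck, and we keep only one. This gives (a).

On any neck satisfying (a), a nonzero difference $\delta$ has period $2\pi im$ in $u$. By Lemma \ref{lem_bloch}, $\delta'/\delta$ is bounded. Its Fourier expansion then gives
$$\delta'/\delta=\beta+O(e^{-D/m})$$
with a fixed $\beta\in\frac1m\Z$. Thus $|\delta|$ is comparable to a multiple of $|z-c|^\beta$. If $\beta\neq0$, there is at most one class of radii at which $\delta\asymp1$. Condition (b) says exactly that no such radius occurs at unbounded depth. We achieve this by subdividing the necks at these finitely many radii.

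Now assume (a) and (b). Convergence on the thick pieces follows from Lemma \ref{lem_bloch} and Proposition \ref{prop_local}. On a neck, each nonzero difference satisfies one of
$$\beta=0\ ,\qquad|\delta|\leq Ce^{-D/m}\ ,\qquad|\delta|\geq C^{-1}e^{D/m}\ .$$
At a point $u_0$ of depth $2R$, rescale the disc $|u-u_0|<R$ in the universal cover to unit size. The difference becomes $\delta_R(v)=R\,\delta(u_0+Rv)$. In the three cases we have, respectively,
$$|\delta_R'|\leq C|\delta_R|\ ,\qquad|\delta_R'|\leq CR^2e^{-R/m}\ ,\qquad|\delta_R'|\leq CR|\delta_R|\leq C|\delta_R|^{3/2}\ .$$
So \eqref{eq_H} holds with $B$ independent of $R$, and Proposition \ref{prop_local} gives \eqref{eq_neck}.
\end{proof}

\subsection{Rational frames}
Fix necks as in Lemma \ref{lem_necks}. Let $U$ be either a region $N(S)$, or a disc of small fixed radius in a thick piece, punctured at its center $c$. Let $d$ be the distance, in the coordinate $\log(z-c)$, to the one or two boundary circles of $U$. For a disc about $z=\infty$ we first change the affine coordinate.

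\begin{lemma}\label{lem_runge}
Let $s$ be a holomorphic section over $U$ with $|s|\leq C|z-c|^\alpha$ on $\{d<10\}$, where $0\leq\alpha<1$. If $U$ is a punctured disc, assume that $\alpha\in\frac1m\Z$ and $|s|=O(|z-c|^\alpha)$ at $c$. For each $\eta>0$ there is a rational section $e$, holomorphic on $U$, such that
$$|e-s|\leq\eta\,|z-c|^\alpha\quad\text{on }\{4\leq d\leq8\}\ .$$
In the disc case, also $|e|=O(|z-c|^\alpha)$ at $c$. The $O$-constants at $c$ may depend on the index.
\end{lemma}
\begin{proof}
Let $\Theta_0(z)=\frac2\pi\int\log|z-y|\,|F|(y)\,d\mathrm{Area}(y)$, so that $\pa_z\pa_{\bar z}\Theta_0=|F|$. The curvature has bounded mass, and its density in the logarithmic coordinate is bounded on $\{d<10\}$. Hence $\Theta_0$ has bounded oscillation on each component of $\{1\leq d\leq9\}$. Its circle means about $c$ are uniformly Lipschitz in $\log|z-c|$. We can therefore choose real $a,a_0$, with $a$ bounded, so that $\Theta=\Theta_0+a\log|z-c|+a_0$ satisfies
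$$C^{-1}\leq e^{-\Theta}|z-c|^{2\alpha+2}\leq C\quad\text{on }\{1\leq d\leq9\}\ .$$
In the disc case there is only one boundary circle, and we take $a=2\alpha+2-1/m$.

Let $\chi$ be the convex function of $\log|z-c|$ which vanishes for $d\geq3$, equals $(3-d)^3$ for $0\leq d\leq3$, and is continued in a fixed $C^2$ manner with linear growth. Let $\chi_0$ be a cutoff function equal to $1$ for $d\geq2$, and to $0$ for $d\leq1$ and outside $U$. Apply \eqref{eq_hormander} on $\C\setminus(\Delta\cup\{c\})$, with the metric $he^{-\Theta-\ell\chi}$, where $\ell\geq1$, and with $f=s\,\pa_{\bar z}\chi_0$. We obtain a holomorphic section $e=\chi_0s-u$ with
$$\int|u|^2e^{-\Theta-\ell\chi}\leq C\exp(-\ell)\ .$$
On $\{3<d<9\}$ the section $u$ is holomorphic and $\chi=0$. The mean value inequality gives the required bound once $\ell$ is large.

At $\Delta\cup\{c,\infty\}$ the weight vanishes to bounded order, so $e$ has poles of bounded order and is rational. In the disc case, $|e|$ vanishes at $c$ to an order in $\frac1m\Z$. By the choice of $a$, this order exceeds $\alpha-\frac1{2m}$, so it is at least $\alpha$.
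\end{proof}

We write $o_S(1)$ for a bound which is independent of the index and tends to zero as $S\to\infty$.

\begin{proposition}\label{prop_frames}
\leavevmode
\begin{itemize}
\item[(i)] Near each point of a thick piece there is a rational frame in which the matrix of $h$ converges smoothly to a positive definite matrix.
\item[(ii)] Let $U=N(S)$ with $S$ large. There are numbers $\alpha_a\in[0,1)$, depending on the index, and rational sections $e_1,\dots,e_n$ forming a frame on $\{d\geq4\}$, with the following property. Let $k$ be the flat metric for which the $e_a$ are orthogonal and $|e_a|_k=|z-c|^{\alpha_a}$. Then $h$ is $o_S(1)$-close to $k$ in $C^2$ on $\{5\leq d\leq7\}$. If $\rho_-=0$, then for each index $h$ and $k$ are mutually bounded near $c$.
\end{itemize}
\end{proposition}
\begin{proof}
We begin with (ii). Let $k_0$ be the flat metric on $U$ which equals $h$ on the boundary circles. For a punctured disc, we solve this Dirichlet problem on the discs of $C$ above $U$ and take the direct image. There is a $k_0$-orthogonal holomorphic frame $s_a$ with $|s_a|_{k_0}=|z-c|^{\alpha_a}$. On an annulus, we find it by diagonalizing the holonomy. On a disc where $z-c=x^\ell$, we multiply a parallel orthogonal frame by $1,x,\dots,x^{\ell-1}$, so that $\alpha_a\in\frac1m\Z$.

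The functions $\log(\frac1n\Tr(k_0^{-1}h)^{\pm1})$ vanish on the boundary circles and are bounded for each index. By \eqref{eq_log} with zero Higgs field and \eqref{eq_neck}, their Laplacians are at least $-C(S+d)^{-2}$. By the maximum principle they are at most $C\log(1+d/S)$. So $k_0^{-1}h=1+o_S(1)$ on $\{d<10\}$.

Apply Lemma \ref{lem_runge} to $s_a$ with $\eta=1/S$. Since $k_0$ is flat, $\log|e_a-s_a|_{k_0}-\alpha_a\log|z-c|$ is subharmonic. Hence $|e_a-s_a|_{k_0}\leq2\eta|z-c|^{\alpha_a}$ on all of $\{d\geq4\}$. The $e_a$ therefore form a frame there, and $k_0^{-1}k=1+o_S(1)$.

On $\{4<d<8\}$, the matrix of $h$ in the local frame $(z-c)^{-\alpha_a}e_a$ is $1+o_S(1)$. By \eqref{eq_neck} and elliptic regularity, its derivatives satisfy interior bounds independent of $S$. Interpolation gives the $C^2$ estimate.

For (i), argue in the same way on a small disc, with $\alpha_a=0$ and $\eta$ small. The curvature is bounded there, so $h$ and $k_0$ are uniformly comparable on the whole disc.
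\end{proof}

\section{Dependence of the limit on the valuation}\label{sec_transfer}
We first show that the limit is stable under errors which are small in $L^1$. We then transport the frames of Proposition \ref{prop_frames} from one family to another.

\subsection{A comparison lemma}
\begin{lemma}\label{lem_compare}
Let $Z\subset\PP^1$ be finite. For $j\in\mathbb N$, let $V_j$ be a holomorphic bundle of rank $n$ on the complement of a finite set, with two metrics $h_j$ and $\tilde h_j$. Let $g_j:(V_j,h_j)\to(V_j,\tilde h_j)$ be the identity. Assume the following.
\begin{itemize}
\item[(i)] On domains exhausting $\PP^1\setminus Z$ there are holomorphic fields $\psi_j$ and locally defined holomorphic projections $\Pi_{I,j}$ such that both $(h_j,\Pi_{I,j},\psi_j)$ and $(\tilde h_j,\Pi_{I,j},\psi_j)$ converge to limiting configurations.
\item[(ii)] Each function $f_{k,j}=\log|\Lambda^kg_j|^2$ is bounded, and $i\pa\bar\pa f_{k,j}\geq-\mu_j$ on $\PP^1$ for positive measures $\mu_j$ of mass tending to zero.
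\end{itemize}
Then the two limits are isomorphic. After passing to a subsequence, the isomorphism matches the two limits of each $\Pi_{I,j}$.
\end{lemma}
\begin{proof}
We pass to subsequences freely. The measure $i\pa\bar\pa f_{k,j}$ has integral zero, so its total variation tends to zero. If $\bar f_{k,j}$ is the mean of $f_{k,j}$, it follows that $f_{k,j}-\bar f_{k,j}\to0$ in $L^1$. Off $Z$ the curvatures are locally bounded, so by \eqref{eq_log} these functions are also locally bounded above. The holomorphic maps $\exp(-\bar f_{k,j}/2)\,\Lambda^kg_j$ therefore converge smoothly to maps $G_k$ between the exterior powers of the limits, with $|G_k|\equiv1$.

Each $G_k$ intertwines the derivations induced by $\psi$ and by the $\Pi_I$. Since its norm is constant, \eqref{eq_bochner} shows that $G_k$ is parallel and intertwines $\psi^\da$ as well.

The $k$th singular value of $g_j$ is locally comparable to the constant $t_{k,j}=\exp((\bar f_{k,j}-\bar f_{k-1,j})/2)$. Divide $1,\dots,n$ into groups $k_{l-1}<k\leq k_l$, so that the $t_{k,j}$ are comparable within a group and $t_{k_l+1,j}/t_{k_l,j}\to0$. Fix a point and pass to the limit in the singular value decompositions there. We obtain orthogonal decompositions $\bigoplus P_l$ and $\bigoplus Q_l$ of the two limiting fibers, and isomorphisms $g^{(l)}:P_l\to Q_l$. Here $g^{(l)}$ is the limit of the $l$th part of $g_j/t_{k_{l-1}+1,j}$.

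These data are determined by the $G_k$. Indeed, $G_{k_l}$ has rank one, with coimage $\det(P_1\oplus\dots\oplus P_l)$ and image $\det(Q_1\oplus\dots\oplus Q_l)$. Moreover,
$$G_{k_{l-1}+1}(\omega\wedge v)=G_{k_{l-1}}(\omega)\wedge g^{(l)}v\qquad\text{for }\omega\in\det(P_1\oplus\dots\oplus P_{l-1}),\ v\in P_l\ .$$
Hence $g=\bigoplus g^{(l)}$ is well defined at every point, and any pair of unitary maps intertwining all the $G_k$ also intertwines $g$. Apply this to parallel transport, to $\exp(i\theta\Pi_I)$, and to $\exp(\psi(\xi)-\psi(\xi)^\da)$ for tangent vectors $\xi$. We find that $g$ is parallel and intertwines $\Pi_I$, $\psi$ and $\psi^\da$. Its unitary polar factor is the required isomorphism.
\end{proof}

\subsection{The transfer theorem}
We return to the setting of Section \ref{subsec_setup}, and let $\ep\in\K$. Over $\PP^1\setminus\st\Delta$, the solutions on $V$ converge to a limiting configuration. A block of the limit at a point arises from a point $y\in C(\K)$ and a cluster $I$ of eigenvalues on $E_y$. We give it the \emph{label}
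$$\bigl(\st y,\ \st(\ep\lambda_I/dz)\bigr)\in\PP^N\times\PP^1\ .$$

\begin{theorem}\label{thm_transfer}
If $(\tau,\ep)$ and $(\tau',\ep')$ have the same type, then $\st\Delta=\st\Delta'$, and the two limiting configurations are isomorphic by an isomorphism preserving labels.
\end{theorem}
\begin{proof}
Choose necks for $\tau$ as in Lemma \ref{lem_necks}. For each large integer $S$, choose frames $e_a$ on the regions $N(S)$ as in Proposition \ref{prop_frames}(ii), and put $\kappa_a^\pm=|\rho_\pm|^{\alpha_a}\in\K$. Cover the thick pieces, enlarged by the collars $\{d\leq8\}$, by finitely many discs carrying frames as in Proposition \ref{prop_frames}(i).

These data, with the poles and degeneracy points of the frames, involve countably many elements of $\K$. Lemma \ref{lem_sigma} gives an embedding $\sigma$ defined on all of them, with $\sigma(\tau,\ep)=(\tau',\ep')$. A prime on an algebraic object denotes its image under $\sigma$. We write $h'$ for the harmonic metric on $V'$.

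\emph{Step 1: what $\sigma$ preserves.} The embedding preserves $\lesssim$ and $\st$. So $\st\Delta'=\st\Delta$, and the necks $(c',\rho'_-,\rho'_+)$ satisfy (a) with the same limiting thick pieces. They satisfy (b), which is elementary. Thus Lemma \ref{lem_necks} applies to $h'$. The primed frames are frames on the corresponding regions.

A family of functions converges locally uniformly to a continuous function $f_0$ of $w$ if and only if $\st f(p)=f_0(\st w(p))$ at all $\K$-points $p$ with $\st w(p)$ in the domain. If $f$ is rational, this is an elementary statement for each value of $\st w(p)$. Hence the transition matrices between the primed frames have the same limits as those between the original frames. As they are holomorphic, they converge smoothly.

The same holds for the matrices of the cluster projections and of the residual field, together with the labels. Indeed, the clusters at a $\K$-point are the classes of eigenvalues of $\vp/dw$ modulo $\MO$, so these objects have elementary descriptions.

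\emph{Step 2: a second metric on $V'$.} Fix $S$. On each disc of the cover, let $H(w)$ be the limit of the matrix of $h$. Give $V'$ the metric whose matrix in the primed frame is $H(w)$. Combine these metrics by a fixed partition of unity. By Step 1, the resulting metric $h^\flat$ has, in each primed frame, the same smooth limit that $h$ has in the original frame.

On a neck with $\rho_-\neq0$, define $\alpha_a'$ by
$$\bigl|\sigma(\kappa_a^+/\kappa_a^-)\bigr|=|\rho_+'/\rho_-'|^{\alpha_a'}\ .$$
Comparisons between integer powers of $\kappa_a^+/\kappa_a^-$ and of $\rho_+/\rho_-$ are preserved by $\sigma$, and $\rho_+/\rho_-$ is unbounded. Therefore $\st\alpha_a'=\st\alpha_a$. If $\rho_-=0$, put $\alpha'_a=\alpha_a\in\frac1m\Z$. Let $k'$ be the flat metric for which the $e_a'$ are orthogonal and
$$|e_a'|_{k'}=|\sigma\kappa_a^+|\,\Bigl|\frac{z-c'}{\rho_+'}\Bigr|^{\alpha_a'}\ .$$
If $\rho_-\neq0$, the same formula holds with $-$ in place of $+$. So on each collar the matrix of $k'$ in the frame $\sigma(e_a/\kappa_a^\pm)$ has the same limit as the matrix of $k$ in the frame $e_a/\kappa_a^\pm$. By Step 1 and Proposition \ref{prop_frames}(ii), $h^\flat$ is $o_S(1)$-close to $k'$ in $C^2$ on $\{5\leq d\leq7\}$.

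If $\rho_-=0$, the mutual boundedness of $h$ and $k$ near $c$ is an algebraic condition. It says that the matrix of the sections $(z-c)^{-\alpha_a}e_a$ in regular frames of $E$ on the sheets, and its inverse, have no negative powers in their Puiseux expansions. Hence $h'$ and $k'$ are mutually bounded near $c'$.

Let $\tilde h$ equal $h^\flat$ on the thick pieces and for $d\leq5$, and equal $k'$ for $d\geq7$, with a fixed cutoff in between.

\emph{Step 3: comparison.} On the thick pieces, both $h'$ and $\tilde h$ satisfy
$$F+[\psi',\psi'^{\da}]\longrightarrow0\ ,$$
where $\psi'$ is the residual field of $\vp'$ on the piece. For $h'$ this follows from Lemma \ref{lem_necks}. For $\tilde h$ it holds because $(\tilde h,\psi')$ has the same limit as $(h,\psi)$. On the necks, \eqref{eq_neck} and Step 2 give
$$\int_{N'(S)}\bigl(|F_{h'}|+|F_{\tilde h}|\bigr)\leq o_S(1)\ .$$

Let $g:(V',h')\to(V',\tilde h)$ be the identity. Apply \eqref{eq_log} to $\Lambda^kg$, using the Higgs field $\psi'$ on the thick pieces and the zero Higgs field on the necks. We obtain
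$$i\pa\bar\pa\log|\Lambda^kg|^2\geq-\mu$$
off $\Delta'$, where $\mu$ has mass at most $o_S(1)$. For each index the function $\log|\Lambda^kg|^2$ is bounded near $\Delta'$, so the inequality holds on $\PP^1$ in the sense of distributions.

For each $S$, choose one index at which this mass bound holds and at which both metrics, with the projections, residual field and labels, are within $1/S$ of their limits on the outer piece. Here we use the $C^S$ norm for the metrics and fields. As $S\to\infty$, the outer pieces exhaust $\PP^1\setminus\st\Delta$. The resulting sequence satisfies the hypotheses of Lemma \ref{lem_compare}. Its two limits are the limiting configurations of $\tau'$ and of $\tau$.
\end{proof}

\section{The compactified Kobayashi--Hitchin map}\label{sec_map}
In this section we pass from types to compactifications and prove the theorems of the Introduction.

\subsection{Extension to the Riemann--Zariski compactification}
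Let $M$ be a complex quasiprojective variety, and $\widehat M$ the inverse limit of its projective compactifications. A point of $\widehat M$ carries less information than a type: it does not distinguish a family lying in a subvariety from one approaching that subvariety extremely fast. Continuity on $M$ makes up the difference.

\begin{proposition}\label{prop_extend}
Let $\xi:M\to Y$ be a continuous map to a compact metric space. For $x\in M(\K)$ put $\xi(x)=\lim\xi(x_i)$. If $\xi(x)$ depends only on the type of $x$, then $\xi$ extends continuously to $\widehat M$.
\end{proposition}
\begin{proof}
Since $M$ is dense in $\widehat M$ and $Y$ is compact, it suffices to show that $\xi(x)$ depends only on the limit of $x$ in $\widehat M$. We may assume that this limit is not in $M$.

Choose a compactification $X\subset\PP^L$, and forms $b_j$ of a common degree cutting out $X\setminus M$. Put $b=\max|b_j|$, evaluated on homogeneous coordinates whose largest entry is $1$. The elements of $\K$ bounded by some power of $b(x)^{-1}$ form a valuation ring. Its maximal ideal $\mathfrak p$ consists of the elements which are $\lesssim b(x)^\ell$ for every $\ell$. A maximal subfield of this ring containing $\C$ is algebraically closed and maps isomorphically onto the residue field. Let $\bar x\in M(\K)$ be the point with coordinates in this subfield which is congruent to $x$ modulo $\mathfrak p$.

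\emph{The limit of $x$ in $\widehat M$ determines the type of $\bar x$.} Let $f,g$ be forms of equal degree. Then $f(\bar x)\lesssim g(\bar x)$ if and only if
\begin{equation}\label{eq_cond}
f(x)\lesssim|g(x)|+b(x)^\ell
\end{equation}
for every $\ell$. Fix $\ell$, and multiply $f$, $g$ and the $b_j^\ell$ by all monomials which bring them to a common degree. These forms define a morphism from $M$ to a projective space. The closure of its graph is a compactification of $M$, and the limit of $x$ there decides whether \eqref{eq_cond} holds.

\emph{We have $\xi(x)=\xi(\bar x)$.} First, for each neighborhood $W$ of $\xi(x)$, there is a semialgebraic set $A\subset M$ containing the family $x$ with $\xi(A)\subset W$. Otherwise the sets $A\setminus\xi^{-1}(W)$ would lie in an ultrafilter on $M$. The tautological family for this ultrafilter would lie in the same sets $\{|f|\leq C|g|\}$ as $x$. It would thus have the same type as $x$ but a different limit in $Y$.

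Suppose now that $\xi(x)\neq\xi(\bar x)$. Choose semialgebraic sets $A$ and $A'$ containing $x$ and $\bar x$, whose images have disjoint closures in $Y$. Since $\xi$ is continuous, the closures of $A$ and $A'$ in $X$ meet only where $b=0$. By the \L ojasiewicz inequality \cite[Cor.\ 2.6.7]{BCR}, there is an $\ell$ such that
$$b(y)^\ell\leq C\operatorname{dist}(y,y')\qquad\text{for }y\in A,\ y'\in A'\ .$$
This contradicts $x\equiv\bar x$ modulo $\mathfrak p$.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm_main}]
We verify the hypothesis of Proposition \ref{prop_extend} for $\Xi:\MD\to\BMH$. Let $x,x'$ have the same type. If they converge in $\MD$, their limits agree and there is nothing to prove. So assume that $t(x)\to\infty$, and put $\ep=(1+t(x))^{-1}$.

The variety $\MD$ is a good quotient of a parameter space carrying a family of Higgs bundles, and the closed orbits are the polystable ones \cite{Si94}. Stratifying the constructible set of closed orbits gives a variety $T$ with a family of polystable Higgs bundles on $\Sigma$, and a surjective morphism $T\to\MD$. Lift $x$ to $\tau\in T(\K)$. By Lemma \ref{lem_sigma} there is a pair $(\tau',\ep')$ of the same type as $(\tau,\ep)$, with $\tau'$ over $x'$.

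Apply Theorem \ref{thm_transfer}, with a fixed embedding of $\Sigma$ and a fixed function $z$. The isomorphism preserves the first label, so it comes from an isomorphism of the limiting configurations on $\Sigma$, off a finite set. It preserves the second label, so it identifies $\lim\ep\vp$ with $\lim\ep'\vp'$. Taking traces of powers gives $|\ep'|\,t(x')\to1$. Hence the normalized leading terms agree up to phase, and $x,x'$ have the same limit in $\BMH$.

This proves that $\widehat\Xi$ exists. Its image is compact and dense, so it is surjective. Part (2) is proved in the Appendix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_arc}]
Embed the family in $\PP^N\times T$ near $0$, and choose $z$ nonconstant on $Y$. All points $\tau\in(T\setminus\{0\})(\K)$ with limit $0$ have the same type, since they define the valuation $\operatorname{ord}_0$ on $\C(T)$. Near a general point of $Y$ the family is smooth and $z$ is a fiber coordinate, so exactly one sheet converges to that point. By Theorem \ref{thm_transfer} with $\ep=0$, all ultrafilters converging to $0$ give the same limiting configuration on the complement of a fixed finite subset of $Y$. Therefore the solutions converge as $s\to0$.
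\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ray}]
Take $T=\C^*$ and $\ep=1/t$. All unbounded $t$ have the same type. Every limit along an ultrafilter is defined on $\Sigma\setminus Z$, by Proposition \ref{prop_local}. A parallel isomorphism extends across isolated points at which both connections are smooth. So Theorem \ref{thm_transfer} gives convergence on $\Sigma\setminus Z$.

The clusters are the distinct eigenvalues of $t\vp$, and the labels identify the blocks with the sheets of the reduced spectral curve. The limit is thus a harmonic bundle $(A,\psi)$ on this curve.

Replacing $t$ by $e^{i\theta}t$ leaves the connections and the labels unchanged, and multiplies the residual field by $e^{i\theta}$. By Theorem \ref{thm_transfer} there is a parallel unitary automorphism $g$, preserving each block, with $g\psi g^{-1}=e^{i\theta}\psi$. Take $\theta/2\pi$ irrational. As in \cite[Lemma 4.1]{Si92}, the eigenbundles of $g$ give a parallel orthogonal grading which $\psi$ shifts by one. A harmonic bundle with such a grading is a polarized complex variation of Hodge structure.
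\end{proof}

\appendix
\section{A family over a nodal spectral curve}
Here we prove Theorem \ref{thm_main}(2), by refining the nodal example of \cite[\S6.3]{HMNW}. We treat $r=2$. The general case follows by adding trivial summands.

Let $q$ be a quadratic differential which is not a square and has a zero $p$ of order two, with $q=z^2dz^2$ near $p$. Let $\pi:\widetilde S\to\Sigma$ be the normalized spectral curve. Choose a line bundle $L$ with $\det\pi_*L=\mathcal O_\Sigma(p)$, and frames $e_\pm$ of $L$ near the two points over $p$. For $b\in\C^*$, let $E_b\subset\pi_*L$ be the subsheaf which agrees with $\pi_*L$ away from $p$ and is generated near $p$ by $be_++e_-$ and $ze_+$. It has trivial determinant and is preserved by the tautological Higgs field $\vp$. The eigensections $v_\pm=ze_\pm$ of $E_b$ satisfy
\begin{equation}\label{eq_v}
v_-(p)=-b\,v_+(p)\ ,\qquad|v_+\wedge v_-|\asymp|z|\ .
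\end{equation}

\begin{proposition}\label{prop_example}
Let $0<\gamma<\frac12$ and $b=t^{-\gamma}$. As $t\to+\infty$, the limiting connection of $(E_b,t\vp)$ has holonomy eigenvalues $-e^{\pm2\pi i\gamma}$ around $p$.
\end{proposition}
\begin{proof}
Work along an ultrafilter. The eigenline bundle in $\pi^*E_b$ is independent of $b$, and the $v_\pm$ are local frames for it. The curvature of its induced metric is at most $|F|$. It therefore has bounded mass, by Lemma \ref{lem_necks}, and it tends to zero away from the zeros of $q$. So there the induced metric converges after multiplication by constants. These constants are bounded above and below, because $\det h$ is fixed and the eigenlines become orthogonal.

In the limit, $\log|v_\pm|=a_\pm\log|z|+O(1)$, with $a_++a_-=1$ by \eqref{eq_v}. The holonomy eigenvalues are $e^{2\pi ia_\pm}$.

On the neck $t^{-1/2}\ll|z|\ll1$, the proof of Lemma \ref{lem_necks} bounds both $|F|$ and $|\nabla\Pi_I|^2$ by $CD^{-2}$. Hence the circle means of $\log|v_\pm|$ have slope $a_\pm+O(D^{-1})$ as functions of $\log|z|$. For fixed large $R$, their values at radius $Rt^{-1/2}$ are
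$$m_\pm=-\bigl(\tfrac12a_\pm+o(1)\bigr)\log t\ .$$

In the coordinate $w=t^{1/2}z$, the eigenvalues of $t\vp$ are $\pm w\,dw$. The Higgs field is then locally bounded by Simpson's estimate \cite[\S2.1]{Mo}, so the solutions converge on the whole $w$-plane. By the mass bound, the sections $e^{-m_\pm}v_\pm$ converge to nonzero eigensections $\bar v_\pm$. Their exterior product vanishes only at $w=0$, to first order. So at most one of them vanishes at $0$.

Suppose that $\bar v_-(0)=0$. Then $\bar v_+,\bar v_-/w$ is a frame, and the eigenprojection $\Pi$ is holomorphic on $\C$. By \eqref{eq_bochner}, $|\Pi|^2\geq1$ is subharmonic, and it tends to $1$ at infinity. So $\Pi$ is orthogonal and parallel, the limit is flat, and $\log|\bar v_+|$ is harmonic on $\C$. This forces $a_+=0$ and $a_-=1$. But then \eqref{eq_v} gives $b\ll e^{m_--m_+}=t^{-1/2+o(1)}$, which is false. In the same way, $\bar v_+(0)=0$ would give $b\gg t^{1/2+o(1)}$.

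Thus neither section vanishes at $0$, and \eqref{eq_v} gives $b\asymp e^{m_--m_+}$. It follows that $a_\pm=\frac12\mp\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}(2)]
Let $X$ be a projective compactification of $\MD$. The map $(t,b)\mapsto[(E_b,t\vp)]\in X$ is given generically by finitely many polynomials in $t$ and $b$. Choose an open interval in $(0,\frac12)$ on which the exponents $k-\gamma l$ of their monomials $t^kb^l$ are pairwise distinct. For $\gamma$ in this interval the same monomial dominates, so the curves $b=t^{-\gamma}$ all have the same limit in $X$. By Proposition \ref{prop_example}, their limits in $\BMH$ are distinct.
\end{proof}

\end{document}
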